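\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mean}{\mathsf M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title{Almost periodicity of higher order and number-on-forehead protocols of constant cost}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k\ge 2$. We show that $f\colon \Z\to\C$ is a $(k-1)$-step nilsequence
exactly when $f(x_1+\ldots+x_k)$ can be approximated uniformly by sums of
products of bounded functions, each of which omits one of the variables. On
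Abelian groups of bounded exponent the same property characterizes the closed
linear span of the polynomial phases of degree less than $k$. We also determine,
on every Abelian group, the functions $f$ for which $f(x_1+\ldots+x_k)$ has
bounded deterministic communication complexity in the number-on-forehead model.
They are the functions that factor through a polynomial map of degree less than
$k$ into a finite Abelian group of bounded order.
\end{abstract}

\section{Introduction and main results}

Fix an integer $k\ge2$ and a discrete Abelian group $G$. By a {\it cylinder
product} we mean a function $u_1\cdots u_k$, where each $u_i\colon G^k\to\C$ is
bounded and does not depend on the $i$th variable. We write $R_k(G)$ for the set
of those $f\colon G\to\C$ for which $f(x_1+\ldots+x_k)$ is a uniform limit of
finite sums of cylinder products. For instance, with the notation
$e(t)=e^{2\pi it}$, the sequence $e(\alpha n^2)$ lies in $R_3(\Z)$, because no
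monomial of $(x_1+x_2+x_3)^2$ contains all three variables.

The class $R_2(G)$ consists of the bounded functions whose translates form a
totally bounded set in the uniform norm. The classical theorem on almost
periodic functions, in the form given to it by Bochner \cite{Bo} and von Neumann
\cite{vN}, therefore says that {\it $R_2(G)$ is the closed linear span of the
characters of $G$.} We address the problem of describing $R_k(G)$ for $k\ge3$.
Two notions are needed for the answer.

Let $L$ be a nilpotent Lie group of class at most $s$, and let $\Lambda$ be a
discrete cocompact subgroup. The space $L/\Lambda$, together with the translation
by an element $\tau\in L$, is an {\it $s$-step nilsystem}. Sequences of the form
$F(\tau^ny)$, with $F\in C(L/\Lambda)$ and $y\in L/\Lambda$, are {\it basic
$s$-step nilsequences}, and their uniform limits are {\it $s$-step
nilsequences}. A map $P$ from $G$ to an Abelian group is a {\it polynomial of
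degree less than $k$} if $\Delta_{h_1}\cdots\Delta_{h_k}P=0$ for all
$h_1,\ldots,h_k\in G$, where $\Delta_hP(x)=P(x+h)-P(x)$.

\begin{theorem}\label{t1}
\begin{enumerate}[{\rm (i)}]
\item $R_k(\Z)$ is the set of $(k-1)$-step nilsequences.
\item If $G$ has bounded exponent, then $R_k(G)$ is the uniformly closed linear
span of the functions $e(P)$, where $P\colon G\to\R/\Z$ is a polynomial of degree
less than $k$.
\end{enumerate}
\end{theorem}

The closest earlier result is due to Host, Kra and Maass \cite{HKM}, who
characterized nilsequences by their behaviour on parallelepipeds. Their condition
refers to the values of $f$ itself, whereas the factors $u_i$ above are
arbitrary; our work in (i) is to pass from the second condition to the first.
Bergelson and Leibman \cite{BL} characterized inverse limits of nilsystems, with
the step left unspecified, by a recurrence property. A measurable counterpart of
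$R_k$, in which null sets are ignored, occurs in Szegedy's higher order Fourier
analysis \cite{Sz}.

For functions with finitely many values the problem belongs to communication
complexity. In the {\it number-on-forehead model} of Chandra, Furst and Lipton
\cite{CFL} there are $k$ players, and the $i$th player sees every coordinate of
$z\in G^k$ except $z_i$. They write bits on a common board, following a
deterministic protocol, until the board determines $f(\Sigma z)$, where
$\Sigma z=z_1+\ldots+z_k$. We ask for which $f$ a bounded number of bits is
enough.

By a {\it $K$-colouring} we mean a tuple $c=(c_1,\ldots,c_k)$ of maps
$c_i\colon G^k\to\{1,\ldots,K\}$ such that $c_i$ does not depend on the $i$th
variable. If $c(z)$ determines $f(\Sigma z)$, then $k\lceil\log_2K\rceil$ bits
suffice. Conversely, a protocol using $b$ bits gives such a colouring with
$K=2^{2^b}$: let $c_i$ list what the $i$th player would write after each
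possible history. The next theorem thus answers the question on all Abelian
groups.

\begin{theorem}\label{t2}
For every $k\ge2$ and $K\ge1$ there is an $M$ with the following property.
Suppose that $G$ is an Abelian group, $f$ is a function on $G$, and
$f(\Sigma z)$ is determined by $c(z)$ for some $K$-colouring $c$. Then
$f=\Gamma\circ P$, where $P$ is a polynomial of degree less than $k$ from $G$ to
an Abelian group $A$ with $|A|\le M$, and $\Gamma$ is a function on $A$.

Conversely, if $f$ has this form, then $f(\Sigma z)$ is determined by an
$|A|$-colouring.
\end{theorem}

For $k=2$ this is elementary, since $f$ then has at most $K$ distinct
translates. For $k\ge3$ we know of earlier results for special classes of
functions only. The cost of testing whether $\Sigma z$ equals a given element is
unbounded on the integers \cite{CFL} and on large finite groups \cite{BGG}.
Chattopadhyay, Krebs, Kouck\'y, Szegedy, Tesson and Th\'erien \cite{CK} settled
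the corresponding question for symmetric languages and for languages with a
neutral letter. On finite groups of bounded exponent, the inequality of Babai,
Nisan and Szegedy \cite{BNS} and the inverse theorem for the Gowers norms show in
a standard way that $f$ is close {\it in the mean} to some $\Gamma\circ P$ (see
Lemma \ref{l6}). That is not a characterization, as the indicator of a single
point is close in the mean to zero. In Theorem \ref{t2} equality holds
everywhere, and no assumption is made on the group. Our proof uses compactness
and does not give an explicit $M$.

We begin with the easy implications. A {\it system} is a compact Hausdorff space
$X$ on which $G$ acts by homeomorphisms $T_a$ $(a\in G)$. Its {\it cubes} are the
elements of the closure of the set
$$\big\{(T_{\omega_1h_1+\ldots+\omega_kh_k}u)_{\omega\in\{0,1\}^k}\colon
u\in X,\ h_1,\ldots,h_k\in G\big\}\subset X^{\{0,1\}^k}.$$
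The set of cubes is invariant under the reflections of $\{0,1\}^k$. The system
is {\it of order $k-1$} if any two cubes that agree at $2^k-1$ vertices are
equal. We shall use \cite[Theorem 1.2]{HKM}: {\it a metrizable $\Z$-system with
a dense orbit is of order $k-1$ if and only if it is an inverse limit of minimal
$(k-1)$-step nilsystems.}

\begin{proposition}\label{p1}
\begin{enumerate}[{\rm (i)}]
\item If $X$ is of order $k-1$, $u\in X$ and $F\in C(X)$, then the function
$x\mapsto F(T_xu)$ is in $R_k(G)$.
\item If $P\colon G\to A$ is a polynomial of degree less than $k$, then
$P(\Sigma z)=c_1(z)+\ldots+c_k(z)$, where $c_i\colon G^k\to A$ does not depend on
$z_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Put $\mathbf 1=(1,\ldots,1)$. The coordinates $\gamma_\omega$
$(\omega\ne\mathbf 1)$ separate the cubes $\gamma$. By the Stone--Weierstrass
theorem, $F(\gamma_{\mathbf 1})$ is a uniform limit, on the set of cubes, of sums
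of products $\prod_{\omega\ne\mathbf 1}F_\omega(\gamma_\omega)$ with
$F_\omega\in C(X)$. On substituting
$\gamma_\omega=T_{\omega_1z_1+\ldots+\omega_kz_k}u$, these products become
cylinder products.

(ii) The identity $\Delta_{z_1}\cdots\Delta_{z_k}P(0)=0$ expresses $P(\Sigma z)$
as a signed sum of the terms $P(\sum_{j\in S}z_j)$, where
$S\subsetneq\{1,\ldots,k\}$. Let $c_i$ collect the terms for which $i$ is the
least index missing from $S$.
\end{proof}

Part (ii) is essentially the protocol of H{\aa}stad and Goldmann \cite{HG}. It
gives the converse statement of Theorem \ref{t2} and one inclusion of Theorem
\ref{t1}(ii). An orbit closure in a $(k-1)$-step nilsystem is a minimal
$(k-1)$-step nilsystem (see \cite{Le}). Hence part (i) shows that $R_k(\Z)$
contains every $(k-1)$-step nilsequence.

Even for $G=\F_2^n$, the group $A$ in Theorem \ref{t2} cannot be required to be
a vector space over $\F_2$. Indeed, the Hamming weight $|x|$, taken modulo $8$,
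is a polynomial of degree less than $4$, and it determines
$f(x)=(-1)^{\binom{|x|}{4}}$. So four players can compute $f(\Sigma z)$ at
constant cost. If $f$ were a function of boundedly many $\F_2$-valued cubics,
then, by Fourier expansion, its correlation with the phase of some such cubic
would be bounded away from zero. This is false for large $n$ by \cite{GT} and
\cite{LMS}.

The remaining implications will follow from two more precise theorems. For
bounded $f\colon G\to\C$, let $X_f$ be the closure of the set of translates of
$f$ in the topology of pointwise convergence. It is a system under the
translations $T_au(x)=u(x+a)$.

\begin{theorem}\label{t3}
Let $G$ be any Abelian group. A bounded function $f\colon G\to\C$ is in $R_k(G)$
if and only if $X_f$ is of order $k-1$.
\end{theorem}

Call $f\colon G\to\C$ {\it $(K,\eps)$-reducible} if there is a $K$-colouring $c$
such that $|f(\Sigma z)-f(\Sigma z')|\le\eps$ whenever $c(z)=c(z')$.

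\begin{theorem}\label{t4}
Let $m,K_1,K_2,\ldots$ be positive integers, and let $\eps>0$. There is an $M$,
depending only on these data and on $k$, with the following property. Suppose
that
\begin{equation}\label{e1}
mG=0,\quad |f|\le1,\quad\text{and $f\colon G\to\C$ is $(K_j,1/j)$-reducible for
all $j$.}
\end{equation}
Then there are an Abelian group $A$ with $|A|\le M$ and a polynomial
$P\colon G\to A$ of degree less than $k$ such that
\begin{equation}\label{e2}
P(x)=P(y)\ \Longrightarrow\ |f(x)-f(y)|\le\eps\qquad(x,y\in G).
\end{equation}
\end{theorem}

Section 2 contains the lemmas. Theorem \ref{t3} and Theorem \ref{t1}(i) are
proved in Section 3, and the other statements in Section 4.

\section{Lemmas}

It is immediate from the definition that $R_k(G)$ is a uniformly closed algebra
of bounded functions, that it contains the constants, and that it is closed
under complex conjugation. If the colouring $c$ shows that $f$ is
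$(K,\eps)$-reducible, then, choosing one value of $f(\Sigma z)$ on each colour
class, we obtain a function $\lambda$ on $\{1,\ldots,K\}^k$ such that
$|\lambda|\le\sup|f|$ and
\begin{equation}\label{e3}
\Big|f(\Sigma z)-\sum_{\tau}\lambda(\tau)\prod_{i=1}^k
1_{\{c_i=\tau_i\}}(z)\Big|\le\eps\qquad(z\in G^k).
\end{equation}

\begin{lemma}\label{l1}
\begin{enumerate}[{\rm (i)}]
\item We have $f\in R_k(G)$ if and only if for every $\eps>0$ there is a $K$ such
that $f$ is $(K,\eps)$-reducible.
\item Translates and pointwise limits of $(K,\eps)$-reducible functions are
$(K,\eps)$-reducible. In particular, $X_f\subset R_k(G)$ for every $f\in R_k(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Sufficiency follows from \eqref{e3}. For necessity, approximate
$f(\Sigma z)$ within $\eps/3$ by a sum $\sum_{j=1}^Ju_{1j}\cdots u_{kj}$ of
cylinder products. Divide the range of $(u_{i1},\ldots,u_{iJ})$ into finitely many
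sets of small diameter, and let $c_i$ record which of them contains the value. If
the diameters are small enough, then the sum varies by at most $\eps/3$ on each
colour class.

(ii) For $T_af$ use the colouring $c(z_1+a,z_2,\ldots,z_k)$. Next let a net
$f_\nu$, with colourings $c^\nu$, converge pointwise to $f$. The set of
$K$-colourings is compact, so we may assume that $c^\nu\to c$ pointwise. If
$c(z)=c(z')$, then eventually $c^\nu(z)=c^\nu(z')$, and hence
$|f(\Sigma z)-f(\Sigma z')|\le\eps$.
\end{proof}

The next lemma is a version of the Ramsey argument of \cite{CFL}; for its
connection with the Hales--Jewett theorem see \cite{CK} and \cite{Sh}. We write
$h_S=\sum_{j\in S}h_j$.

\begin{lemma}\label{l2}
There is an $r=r(k,K)$ such that, whenever $f$ is $(K,\eps)$-reducible and
$x,h_1,\ldots,h_r\in G$, we have $|f(x+h_S)-f(x)|\le\eps$ for some nonempty
$S\subset\{1,\ldots,r\}$.
\end{lemma}

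\begin{proof}
By the Hales--Jewett theorem \cite{HJ} we can choose $r$ so that every colouring
of $\{1,\ldots,k\}^r$ with $K^k$ colours has a monochromatic combinatorial line.
Put $y=x+h_1+\ldots+h_r$. To a word $w\in\{1,\ldots,k\}^r$ assign the point
$z(w)\in G^k$ with coordinates
$$z(w)_i=\delta_{i1}\,y-\sum_{j\colon w_j=i}h_j ,$$
and colour $w$ by $c(z(w))$. Note that $\Sigma z(w)=x$. We get a nonempty set $S$
and words $w^1,\ldots,w^k$ of the same colour which agree outside $S$ and satisfy
$w^i_j=i$ for $j\in S$. Define $z\in G^k$ by
$$z_i=\delta_{i1}\,y-\sum_{j\notin S\colon w^1_j=i}h_j .$$
Then $\Sigma z=x+h_S$, and $z$ differs from $z(w^i)$ in the $i$th coordinate at
most. Hence $c_i(z)=c_i(z(w^i))=c_i(z(w^1))$ for every $i$. Thus
$c(z)=c(z(w^1))$, and the assertion follows.
\end{proof}

Two points $u,v$ of a system are {\it proximal} if $T_{a_\nu}u$ and $T_{a_\nu}v$
converge to the same point for some net $a_\nu$. The system is {\it distal} if no
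two distinct points are proximal, and {\it minimal} if every orbit is dense. By a
theorem of Ellis, {\it every orbit closure in a distal system is minimal} (see
\cite[Chapter 5]{Au}).

\begin{lemma}\label{l3}
If $f\in R_k(G)$, then $X_f$ is distal and minimal.
\end{lemma}

\begin{proof}
Suppose that $u\ne v$ are proximal points of $X_f$, and put $g=u-v$. Then
$g\in R_k(G)$, and $T_{a_\nu}g\to0$ pointwise for some net $a_\nu$. Choose $x$
with $|g(x)|=2\eps>0$, and choose $K$ so that $g$ is $(K,\eps)$-reducible. We
select $h_1,h_2,\ldots$ successively among the $a_\nu$ so that
$$|g(x+h_S+h_j)|<\eps\quad\text{for every }S\subset\{1,\ldots,j-1\},$$
including the empty set. Then $|g(x+h_S)-g(x)|>\eps$ for every nonempty finite
$S$, contrary to Lemma \ref{l2}. So $X_f$ is distal. Being an orbit closure, it is
also minimal.
\end{proof}

Let $X$ be a minimal distal system, and let $\Omega=I_1\times\ldots\times I_k$,
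where the $I_i$ are nonempty finite sets. Denote by $H(\Omega)$ the group of maps
$\alpha\colon\Omega\to G$ of the form
$$\alpha(j)=a_1(j_1)+\ldots+a_k(j_k),\qquad a_i\colon I_i\to G.$$
It acts on the arrays $\gamma\in X^\Omega$ by
$(\alpha\gamma)(j)=T_{\alpha(j)}\gamma(j)$. This action is distal, since the
corresponding entries of two proximal arrays are proximal in $X$.

Let $Q(\Omega)$ be the orbit closure of a constant array. As $X$ is minimal,
$Q(\Omega)$ contains every constant array and does not depend on the one chosen.
By Ellis' theorem it is minimal under $H(\Omega)$. The elements of
$Q(\{0,1\}^k)$ are exactly the cubes. Observe also that if
$\sigma\colon\Omega_1\to\Omega_2$ is a product of maps between the factors, then
$\gamma\in Q(\Omega_2)$ implies $\gamma\circ\sigma\in Q(\Omega_1)$.

The following lemma extends to arrays the gluing argument for cubes in distal
systems (see \cite{HKM} and \cite{GGY}).

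\begin{lemma}\label{l4}
Let $X$ be minimal and distal, $\Omega=\{0,\ldots,N\}^k$ with $N\ge1$, and
$\gamma\in X^\Omega$. Suppose that the restriction of $\gamma$ to
$\{0,j_1\}\times\ldots\times\{0,j_k\}$ is a cube whenever
$1\le j_1,\ldots,j_k\le N$. Then $\gamma\in Q(\Omega)$.
\end{lemma}

\begin{proof}
We first prove a gluing statement for an arbitrary product
$B=I_1\times\ldots\times I_k$. Suppose that $I_i=I'\cup I''$ and
$I'\cap I''=\{0\}$ for some $i$. Let $B'$ and $B''$ be obtained from $B$ by
replacing $I_i$ with $I'$ and with $I''$, respectively. We claim that if
$\beta\in X^B$, $\beta|_{B'}\in Q(B')$ and $\beta|_{B''}\in Q(B'')$, then
$\beta\in Q(B)$.

The restriction map $H(B)\to H(B')$ is onto, and $Q(B')$ is minimal. By
compactness, the orbit closure of $\beta$ therefore contains an array $\beta_0$
that is constant on $B'$. We still have $\beta_0|_{B''}\in Q(B'')$, since
$Q(B'')$ is closed and invariant. Let $\sigma\colon B\to B''$ replace the $i$th
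coordinate by $0$ when it lies in $I'$, and change nothing else. Then
$\beta_0=(\beta_0|_{B''})\circ\sigma\in Q(B)$. By Ellis' theorem $\beta$ belongs
to the orbit closure of $\beta_0$, and the claim follows.

Now we show by induction on $i$ that $\gamma|_B\in Q(B)$ for all sets
$$B=\{0,\ldots,N\}^i\times\{0,j_{i+1}\}\times\ldots\times\{0,j_k\}
\qquad(1\le j_{i+1},\ldots,j_k\le N).$$
For $i=0$ this is the hypothesis. To go from $i-1$ to $i$, use the claim to glue
the sets $\{0,1\},\{0,2\},\ldots,\{0,N\}$ one after another in the $i$th
coordinate. The case $i=k$ is the statement of the lemma.
\end{proof}

An {\it invariant mean} on $G$ is a positive, translation invariant linear
functional on $\ell^\infty(G)$ that takes the value $1$ at the function $1$. Every
Abelian group has a F{\o}lner net, and each weak$^*$ cluster point of the averages
along such a net is an invariant mean. We denote the average over a finite set by
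$\E$.

We need the following case of a theorem of Zorin-Kranich \cite{ZK}, which extends
the convergence theorems of Tao and Walsh. {\it Let $S_1,\ldots,S_k$ be commuting
measure preserving actions of a countable Abelian group on a probability space,
and let $F_1,\ldots,F_k$ be bounded measurable functions. Then
$\E_{n\in\Phi_N}\prod_iF_i\circ S_i^n$ converges in $L^2$ for every F{\o}lner
sequence $(\Phi_N)$.} In view of Theorem \ref{t3}, part (i) of the next lemma is
a form of the unique ergodicity of systems of finite order, for which see
Ackelsberg, Jamneshan and Shalom \cite{AJS}. We derive it directly from the
colourings.

\begin{lemma}\label{l5}
Let $f\in R_k(G)$.
\begin{enumerate}[{\rm (i)}]
\item All invariant means take the same value $\Mean(f)$ at $f$.
\item We have $\Mean(g)=\Mean(f)$ for every $g\in X_f$.
\item If $f\ge0$ and $\Mean(f)=0$, then $f=0$.
\end{enumerate}
\end{lemma}

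\begin{proof}
(i) Suppose first that $G$ is countable. We show that the averages of $f$
converge along every F{\o}lner sequence. Fix $\eps>0$, and take $c$ and $\lambda$
as in \eqref{e3}. Put $Z=\{z\in G^k\colon\Sigma z=0\}$. For $n\in G$, let
$n^{(i)}\in G^k$ have $n$ in the $i$th place and $0$ elsewhere. If $z\in Z$, then
$$\Sigma(z+n^{(k)})=n,\qquad c_i(z+n^{(k)})=c_i(z+n^{(k)}-n^{(i)}),$$
and $n^{(k)}-n^{(i)}\in Z$.

Let $Y$ be the pointwise closure of the set of $Z$-translates of $c|_Z$, and let
$\mu$ be a $Z$-invariant Borel probability measure on $Y$. Let $S_i^n$ be the
translation of $Y$ by $n^{(k)}-n^{(i)}$, and let $F_{i,t}$ be the indicator of the
clopen set $\{y\in Y\colon y(0)_i=t\}$. Applying \eqref{e3} at $z+n^{(k)}$, we get
$$\Big|f(n)-\sum_\tau\lambda(\tau)\prod_{i=1}^kF_{i,\tau_i}(S_i^ny)\Big|\le\eps$$
for every translate $y$ of $c|_Z$, and hence for every $y\in Y$. Integrate with
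respect to $\mu$. By the theorem just quoted, $f$ is within $\eps$ of a function
whose averages converge along every F{\o}lner sequence. Since $\eps$ is arbitrary,
$f$ has this property too.

Now let $G$ be arbitrary. We may assume that $f$ is real. Suppose that one
invariant mean of $f$ is less than $s$ and another is greater than $t$, where
$s<t$. For a nonempty finite $\Phi\subset G$, the function
$x\mapsto\E_{y\in\Phi}f(x+y)$ has the same means as $f$. So it is less than $s$ at
some point $a(\Phi)$, and greater than $t$ at some point $b(\Phi)$. There is a
countable subgroup $G_0$ that contains $a(\Phi)$ and $b(\Phi)$ for all nonempty
finite $\Phi\subset G_0$. Take a F{\o}lner sequence $(\Phi_N)$ in $G_0$, and
alternate the sets $\Phi_N+a(\Phi_N)$ and $\Phi_N+b(\Phi_N)$. We obtain a
F{\o}lner sequence along which the averages of $f|_{G_0}\in R_k(G_0)$ diverge, a
contradiction.

(ii) There is an ultrafilter $\cV$ on $G$ such that $g=\lim_{a\to\cV}T_af$
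pointwise. If $\mathsf m$ is an invariant mean, then so is
$\varphi\mapsto\mathsf m(\lim_{a\to\cV}T_a\varphi)$. Evaluating it at $f$ and
using (i), we get $\mathsf m(g)=\Mean(f)$.

(iii) Suppose that $f(x_0)>\eta>0$. By Lemma \ref{l3}, finitely many translates
of the nonempty open set $\{u\in X_f\colon u(x_0)>\eta\}$ cover $X_f$. Hence
there are $a_1,\ldots,a_l\in G$ with $\sum_jf(x+a_j)>\eta$ for all $x$, and so
$\Mean(f)\ge\eta/l>0$.
\end{proof}

For a finite group $G$ and $u\colon G\to\C$, the Gowers norm is given by
$$\|u\|_{U^k}^{2^k}=\E_{x,h_1,\ldots,h_k\in G}\prod_{S\subset\{1,\ldots,k\}}
\mathcal C^{|S|}u(x+h_S),$$
where $\mathcal C$ is complex conjugation. If $|v_i|\le1$ and $v_i$ does not
depend on $z_i$, then $k$ applications of the Cauchy--Schwarz inequality, as in
\cite{BNS}, give
\begin{equation}\label{e4}
\big|\E_{z\in G^k}\,u(\Sigma z)\,v_1(z)\cdots v_k(z)\big|\le\|u\|_{U^k}.
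\end{equation}
We shall apply the inverse theorem of Jamneshan, Shalom and Tao \cite{JST}. {\it
For all $m$, $k$ and $\theta>0$ there is a $\delta>0$ such that, if $G$ is finite,
$mG=0$, $|u|\le1$ and $\|u\|_{U^k}>\theta$, then
$|\E_{x\in G}\,u(x)e(-Q(x))|\ge\delta$ for some polynomial $Q\colon G\to\R/\Z$ of
degree less than $k$.} For prime $m$ this is the theorem of Tao and Ziegler
\cite{TZ}.

\begin{lemma}\label{l6}
Let $m,K_1,K_2,\ldots$ and $\eta>0$ be given. There is an $M_0$ such that,
whenever $G$ is finite and \eqref{e1} holds, we have
$\E_{x\in G}|f(x)-\Gamma(P(x))|^2\le\eta$ for some Abelian group $A$ with
$|A|\le M_0$, some polynomial $P\colon G\to A$ of degree less than $k$, and some
$\Gamma\colon A\to\C$ with $|\Gamma|\le1$.
\end{lemma}

\begin{proof}
This is the usual energy increment argument. Fix $j\ge4/\eta$, and start with
$P=0$. Given $P$, let $\E(f|P)$ be the conditional expectation of $f$ on the level
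sets of $P$, and put $u=f-\E(f|P)$. Then $|u|\le2$. If $\|u\|_2^2\le\eta$, we
stop. Otherwise \eqref{e3} and \eqref{e4} yield
$$\eta<\|u\|_2^2=\E_{z\in G^k}\,u(\Sigma z)\overline{f(\Sigma z)}
\le\frac2j+K_j^k\,\|u\|_{U^k},$$
and so $\|u/2\|_{U^k}>\eta/(4K_j^k)$. The inverse theorem gives a polynomial $Q$
of degree less than $k$ with $|\E\,u\,e(-Q)|\ge\delta$, where $\delta>0$ depends
only on $m,k,K_j$ and $\eta$. We may assume that $Q(0)=0$.

If a polynomial has degree less than $s+1$, where $s\ge1$, then its $s$-fold
differences are additive in each increment, and so they are annihilated by $m$.
Thus multiplication by $m$ lowers the degree. It follows that $m^{k-1}Q=0$, that
is, $Q$ takes its values in a group of order $m^{k-1}$.

Replace $P$ by $P_1=(P,Q)$. Since $e(Q)$ is a function of $P_1$, we have
$$\|\E(f|P_1)\|_2^2-\|\E(f|P)\|_2^2=\|\E(u|P_1)\|_2^2\ge\delta^2 .$$
The process therefore stops after at most $\delta^{-2}$ steps, and then
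$\E(f|P)$ is the required function $\Gamma\circ P$.
\end{proof}

\section{Proof of Theorem \ref{t3}}

If $X_f$ is of order $k-1$, then $f\in R_k(G)$ by Proposition \ref{p1}(i), applied
to the function $F(u)=u(0)$ and the point $f$.

Conversely, let $f\in R_k(G)$. By Lemma \ref{l3}, $X_f$ is minimal and distal. We
first prove that a cube which equals $u$ at every vertex other than $\mathbf 1$
must equal $u$ at $\mathbf 1$ as well. The reason is that any other value would
force $f$ to realize too many patterns. (A related connection between cubes and
combinatorial independence appears in \cite{DD}.)

Suppose that there is such a cube with value $v\ne u$ at $\mathbf 1$. Translating
it, we may assume that $|u(0)-v(0)|=3\eps>0$. Choose a $K$-colouring $c$ showing
that $f$ is $(K,\eps)$-reducible.

Let $N\ge1$ and $\Omega=\{0,\ldots,N\}^k$, and let $E\subset\{1,\ldots,N\}^k$ be
arbitrary. Define an array $\gamma$ by $\gamma(j)=v$ for $j\in E$ and
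$\gamma(j)=u$ for $j\in\Omega\setminus E$. The restriction of $\gamma$ to
$\{0,j_1\}\times\ldots\times\{0,j_k\}$ is either constant or the given cube. Hence
$\gamma\in Q(\Omega)$ by Lemma \ref{l4}. Since $Q(\Omega)$ is the orbit closure of
the constant array $f$, there are maps $a_i\colon\{0,\ldots,N\}\to G$ such that
\begin{equation}\label{e5}
\big|f\big(a_1(j_1)+\ldots+a_k(j_k)\big)-\gamma(j)(0)\big|<\eps\qquad(j\in\Omega).
\end{equation}
Colour $j\in\{1,\ldots,N\}^k$ by $c(a_1(j_1),\ldots,a_k(j_k))$. If $j\in E$ and
$j'\notin E$, then the corresponding values of $f$ in \eqref{e5} differ by more
than $\eps$, and so $j$ and $j'$ have different colours. Thus $E$ is a union of
colour classes.

The $i$th component of the colour of $j$ does not depend on $j_i$. There are at
most $K^{kN^{k-1}}$ colourings of $\{1,\ldots,N\}^k$ with this property, and each
has at most $2^{K^k}$ unions of colour classes. As $E$ was arbitrary, we obtain
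$$2^{N^k}\le K^{kN^{k-1}}\cdot2^{K^k},$$
which fails for large $N$. This proves our first assertion.

Now let $\gamma$ and $\gamma'$ be cubes that agree at $2^k-1$ vertices. By
symmetry we may assume that the remaining vertex is $\mathbf 1$. The set of cubes
is minimal under $H(\{0,1\}^k)$, so there is a net $\alpha_\nu$ in this group such
that $\alpha_\nu\gamma$ tends to a constant cube. Passing to a subnet, we may
assume that $\alpha_\nu\gamma'$ converges as well. Its limit is a cube that agrees
with the constant cube outside $\mathbf 1$, and hence everywhere. Therefore
$\gamma(\mathbf 1)$ and $\gamma'(\mathbf 1)$ are proximal, and so they are equal.
Thus $X_f$ is of order $k-1$. \hfill$\square$

\begin{proof}[Proof of Theorem \ref{t1}{\rm (i)}]
Let $f\in R_k(\Z)$. The system $X_f$ is metrizable and minimal. By Theorem
\ref{t3} and the theorem of Host, Kra and Maass quoted in Section 1, it is an
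inverse limit of $(k-1)$-step nilsystems. The continuous function $F(u)=u(0)$ is
therefore a uniform limit of continuous functions that factor through these
nilsystems. Hence $f(n)=F(T_nf)$ is a $(k-1)$-step nilsequence. The other
inclusion was shown in Section 1.
\end{proof}

\section{Proof of Theorems \ref{t4} and \ref{t2}}

\begin{proof}[Proof of Theorem \ref{t4}]
We treat finite groups first. If no $M$ works for all of them, then for every $n$
there are a finite group $G_n$ and a function $f_n$ satisfying \eqref{e1} such
that \eqref{e2} fails for every polynomial of degree less than $k$ from $G_n$ to a
group of order at most $n$.

Let $\cU$ be a nonprincipal ultrafilter on the positive integers. Put
$$G=\prod_nG_n,\qquad f(x)=\lim_{n\to\cU}f_n(x_n)\quad(x=(x_n)\in G).$$
The limits along $\cU$ of the colourings belonging to the $f_n$ show that $f$ is
$(K_j,1/j)$-reducible for every $j$. Thus $f\in R_k(G)$.

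Let $\cP$ be the family of maps $P(x)=\lim_{n\to\cU}P_n(x_n)$, where the $P_n$
are polynomials of degree less than $k$ from $G_n$ to one and the same finite
Abelian group. Each $P\in\cP$ is a polynomial of degree less than $k$, and so, by
Proposition \ref{p1}(ii), every complex valued function of $P$ is in $R_k(G)$. The
family $\cP$ is closed under translation and under forming pairs $(P,Q)$.

We show that for every $\eta>0$ there are $Q\in\cP$ and a function $\Gamma$ with
\begin{equation}\label{e6}
\Mean\big(|f-\Gamma\circ Q|^2\big)\le\eta .
\end{equation}
Apply Lemma \ref{l6} to $f_n$ to get $Q_n\colon G_n\to A_n$ and $\Gamma_n$. The
orders of the $A_n$ are bounded, so we may identify $A_n$ with a fixed group $A$
for all $n$ in some set belonging to $\cU$; the other indices play no role. Let
$Q$ and $\Gamma$ be the limits of $Q_n$ and $\Gamma_n$ along $\cU$. Put
$g_n=|f_n-\Gamma_n\circ Q_n|^2$ and $g=|f-\Gamma\circ Q|^2$, so that
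$g\in R_k(G)$.

Let $\Phi\subset G$ be finite and nonempty. The average of $g_n$ over $G_n$ is at
most $\eta$, so there is an $x_n\in G_n$ with
$\E_{y\in\Phi}\,g_n(x_n+y_n)\le\eta$. For $x=(x_n)$ this gives
$\E_{y\in\Phi}\,g(x+y)\le\eta$. Translating the members of a F{\o}lner net in this
way and taking a cluster point, we get an invariant mean whose value at $g$ is at
most $\eta$. Now \eqref{e6} follows from Lemma \ref{l5}(i).

Next we turn \eqref{e6} into a pointwise statement. We claim that there is a
$P\in\cP$ such that
\begin{equation}\label{e7}
P(x)=P(y)\ \Longrightarrow\ |f(x)-f(y)|<\eps\qquad(x,y\in G).
\end{equation}
Suppose not. For each $P\in\cP$ choose $x_P,y_P\in G$ with $P(x_P)=P(y_P)$ and
$|f(x_P)-f(y_P)|\ge\eps$. Since $\cP$ is closed under forming pairs, there is an
ultrafilter $\cV$ on $\cP$ that contains the set
$\{P\colon Q\text{ is a function of }P\}$ for every $Q\in\cP$. If $\varphi$ is a
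bounded complex valued function on $G$, or a map from $G$ to a finite set, put
$$\varphi'(t)=\lim_{P\to\cV}\varphi(t+x_P),\qquad
\varphi''(t)=\lim_{P\to\cV}\varphi(t+y_P)\qquad(t\in G).$$
For $Q\in\cP$ and $t\in G$, the translate $Q(t+\cdot)$ is in $\cP$. Hence
$Q(t+x_P)=Q(t+y_P)$ for all $P$ in a set belonging to $\cV$. This means that
$Q'=Q''$.

Take $Q$, $\Gamma$ and $g$ as in the proof of \eqref{e6}. Then
$$|f'-f''|^2\le2|f'-\Gamma\circ Q'|^2+2|f''-\Gamma\circ Q''|^2=2g'+2g''.$$
Here $f',f''\in X_f\subset R_k(G)$ and $g',g''\in X_g$. By Lemma \ref{l5}(ii),
$\Mean(|f'-f''|^2)\le4\eta$. As $\eta$ was arbitrary, Lemma \ref{l5}(iii) gives
$f'=f''$. But $|f'(0)-f''(0)|\ge\eps$ by the choice of $x_P$ and $y_P$. This
contradiction proves \eqref{e7}.

Let the map $P$ in \eqref{e7} be the limit of the polynomials
$P_n\colon G_n\to A$. For $n\ge|A|$, the choice of $f_n$ provides
$x_n,y_n\in G_n$ with $P_n(x_n)=P_n(y_n)$ and $|f_n(x_n)-f_n(y_n)|>\eps$. Put
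$x_n=y_n=0$ for smaller $n$. Then the points $x=(x_n)$ and $y=(y_n)$ violate
\eqref{e7}. The theorem is thus proved for finite groups.

The same $M$ works for an arbitrary group $G$ with $mG=0$. Indeed, $G$ is the
directed union of its finite subgroups $H$, and each $f|_H$ satisfies \eqref{e1}.
Choose polynomials $P_H\colon H\to A_H$ that satisfy \eqref{e2} on $H$, with
$|A_H|\le M$. Take an ultrafilter on the set of finite subgroups that contains
$\{H\colon x\in H\}$ for every $x\in G$. Along it, the isomorphism type of $A_H$
is constant, and the pointwise limit of the $P_H$ is the required polynomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}{\rm (ii)}]
Let $f\in R_k(G)$; we may assume that $|f|\le1$. By Lemma \ref{l1} and Theorem
\ref{t4}, for every $\eps>0$ the function $f$ is uniformly within $\eps$ of some
$\Gamma\circ P$, where $P$ is a polynomial of degree less than $k$ into a finite
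Abelian group $A$. Expanding $\Gamma$ in the characters of $A$ writes
$\Gamma\circ P$ as a linear combination of phases of polynomials of degree less
than $k$. The other inclusion was shown in Section 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The function $f$ takes at most $L=K^k$ values. We may assume that they belong to
$\{1/L,2/L,\ldots,1\}$, and then $f$ is $(K,0)$-reducible. Let $r=r(k,K^2)$ be as
in Lemma \ref{l2}, and put $m=(L^r)!$. We show that
\begin{equation}\label{e8}
f(x+mh)=f(x)\qquad(x,h\in G).
\end{equation}
The sequence $g(t)=f(x+th)$ $(t\in\Z)$ is $(K,0)$-reducible, as the colouring
$c(x+t_1h,t_2h,\ldots,t_kh)$ shows. By the pigeonhole principle there are
$0\le s<s'\le L^r$ such that
$$d(t)=g(t+s)-g(t+s')$$
vanishes for $t=1,\ldots,r$. The sequence $d$ is $(K^2,0)$-reducible. Apply Lemma
\ref{l2} to $d$, once with $h_1=\ldots=h_r=1$ and once with
$h_1=\ldots=h_r=-1$. We find that each occurrence of a value of $d$ is repeated
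at distance at most $r$ to the right, and also to the left. Consequently every
value of $d$ occurs in every block of $r$ consecutive integers, and so $d=0$. Thus
$g$ has period $s'-s$, which divides $m$. This proves \eqref{e8}.

By \eqref{e8}, $f$ induces a function $\bar f$ on $\bar G=G/mG$. Let
$\sigma\colon\bar G\to G$ select an element from each coset. Then
$$\bar f(z_1+\ldots+z_k)=f\big(\sigma(z_1)+\ldots+\sigma(z_k)\big)
\qquad(z_1,\ldots,z_k\in\bar G),$$
and so the colouring $c(\sigma(z_1),\ldots,\sigma(z_k))$ shows that $\bar f$ is
$(K,0)$-reducible. Apply Theorem \ref{t4} to $\bar f$, with $K_j=K$ for all $j$ and
with $\eps=1/(2L)$. We obtain a polynomial of degree less than $k$ from $\bar G$
to an Abelian group whose order is bounded in terms of $k$ and $K$. Distinct
values of $\bar f$ differ by at least $1/L$, so $\bar f$ is constant on the level
sets of this polynomial. Its composition with the quotient map $G\to\bar G$ is the
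required $P$. The converse statement was proved in Section 1.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJS} E. Ackelsberg, A. Jamneshan and O. Shalom, Unique ergodicity of
systems of finite order and the density finite sums theorem in arbitrary abelian
groups, arXiv:2611.09333.

\bibitem{Au} J. Auslander, {\it Minimal Flows and Their Extensions,}
North-Holland, 1988.

\bibitem{BNS} L. Babai, N. Nisan and M. Szegedy, Multiparty protocols,
pseudorandom generators for logspace, and time-space trade-offs, {\it J. Comput.
System Sci.} {\bf 45} (1992), 204--232.

\bibitem{BGG} R. Beigel, W. Gasarch and J. Glenn, The multiparty communication
complexity of Exact-$T$: improved bounds and new problems, {\it Proc. MFCS 2006,}
146--156.

\bibitem{BL} V. Bergelson and A. Leibman, ${\rm IP}_r^*$-recurrence and
nilsystems, {\it Adv. Math.} {\bf 339} (2018), 642--656.

\bibitem{Bo} S. Bochner, Beitr\"age zur Theorie der fastperiodischen Funktionen
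I, {\it Math. Ann.} {\bf 96} (1927), 119--147.

\bibitem{CFL} A. K. Chandra, M. L. Furst and R. J. Lipton, Multi-party protocols,
{\it Proc. STOC 1983,} 94--99.

\bibitem{CK} A. Chattopadhyay, A. Krebs, M. Kouck\'y, M. Szegedy, P. Tesson and
D. Th\'erien, Languages with bounded multiparty communication complexity, {\it
Proc. STACS 2007,} 500--511.

\bibitem{DD} P. Dong, S. Donoso, A. Maass, S. Shao and X. Ye, Infinite-step
nilsystems, independence and complexity, {\it Ergodic Theory Dynam. Systems}
{\bf 33} (2013), 118--143.

\bibitem{GGY} E. Glasner, Y. Gutman and X. Ye, Higher order regionally proximal
equivalence relations for general minimal group actions, {\it Adv. Math.}
{\bf 333} (2018), 1004--1041.

\bibitem{GT} B. Green and T. Tao, The distribution of polynomials over finite
fields, with applications to the Gowers norms, {\it Contrib. Discrete Math.}
{\bf 4} (2009), no. 2, 1--36.

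\bibitem{HJ} A. W. Hales and R. I. Jewett, Regularity and positional games, {\it
Trans. Amer. Math. Soc.} {\bf 106} (1963), 222--229.

\bibitem{HG} J. H{\aa}stad and M. Goldmann, On the power of small-depth threshold
circuits, {\it Comput. Complexity} {\bf 1} (1991), 113--129.

\bibitem{HKM} B. Host, B. Kra and A. Maass, Nilsequences and a structure theorem
for topological dynamical systems, {\it Adv. Math.} {\bf 224} (2010), 103--129.

\bibitem{JST} A. Jamneshan, O. Shalom and T. Tao, Polynomial towers and inverse
Gowers theory for bounded-exponent groups, arXiv:2601.00961.

\bibitem{Le} A. Leibman, Pointwise convergence of ergodic averages for polynomial
sequences of translations on a nilmanifold, {\it Ergodic Theory Dynam. Systems}
{\bf 25} (2005), 201--213.

\bibitem{LMS} S. Lovett, R. Meshulam and A. Samorodnitsky, Inverse conjecture for
the Gowers norm is false, {\it Theory Comput.} {\bf 7} (2011), 131--145.

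\bibitem{vN} J. von Neumann, Almost periodic functions in a group I, {\it Trans.
Amer. Math. Soc.} {\bf 36} (1934), 445--492.

\bibitem{Sh} A. Shraibman, A note on multiparty communication complexity and the
Hales--Jewett theorem, {\it Inform. Process. Lett.} {\bf 139} (2018), 44--48.

\bibitem{Sz} B. Szegedy, On higher order Fourier analysis, arXiv:1203.2260.

\bibitem{TZ} T. Tao and T. Ziegler, The inverse conjecture for the Gowers norm
over finite fields in low characteristic, {\it Ann. Comb.} {\bf 16} (2012),
121--188.

\bibitem{ZK} P. Zorin-Kranich, Norm convergence of multiple ergodic averages on
amenable groups, {\it J. Anal. Math.} {\bf 130} (2016), 219--241.

\end{thebibliography}

\end{document}
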